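\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{defns}{Definition}
\newtheorem*{props}{Main Properties}
\newtheorem*{exthm}{Existence Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\cC{\mathcal C}\newcommand\cF{\mathcal F}\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}\newcommand\cP{\mathcal P}\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}\newcommand\cV{\mathcal V}\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}\newcommand\oh{\mathcal O}
\renewcommand\AA{\mathbb A}\newcommand\CC{\mathbb C}\newcommand\GG{\mathbb G}
\newcommand\PP{\mathbb P}\newcommand\RR{\mathbb R}
\newcommand\fh{\mathfrak h}\newcommand\sst{\mathrm{ss}}\newcommand\git{/\!/}

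\begin{document}

\title{The Kempf--Ness theorem for Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kempf--Ness theorem, and its converse, for complex Artin stacks which need not be quotient stacks. We also characterize the stacks admitting a separated good moduli space in terms of their classical topology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The quotient of a complex variety by a reductive group has two classical constructions. Mumford's uses invariant functions. That of Kempf and Ness (\cite{KN}) minimizes a convex function on each orbit and divides the set of minimizers by a compact group. The second is the model for the differential-geometric approach to moduli, in which one looks for a best metric on each object.

Alper's good moduli spaces (\cite{Alp}) free the first construction from the group action. In the introduction to that paper, Alper asked for intrinsic conditions under which a good moduli space exists, and suggested combining a topological condition with reductivity of the stabilizers of closed points. Alper, Halpern-Leistner and Heinloth (\cite{AHLH}) found necessary and sufficient valuative conditions, $\Theta$-reductivity and $S$-completeness; see \cite{AHL} for a survey.

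In this paper we free the second construction from the group action. We show that convexity, uniqueness of minimizers and reductivity are enough to produce a moduli space, and that every separated good moduli space over $\CC$ is produced in this way.

\subsection{Kempf--Ness functionals and their properties}\label{intro_def}

Let $\cX$ be an Artin stack of finite type over $\CC$ with affine diagonal, regarded also as a topological stack. Let $\cL$ be a line bundle on $\cX$. By an \emph{orbistack} we mean a topological stack with Hausdorff orbit space which is locally the quotient of a locally compact space by a compact Lie group (see Section \ref{orbistacks}). In the following definition, one should think of $\cM$ as the stack of objects of $\cX$ equipped with a metric, up to isometry.

\begin{defns}
A \emph{Kempf--Ness functional} on $(\cX,\cL)$ consists of an orbistack $\cM$, a representable open surjection $p:\cM\to\cX$, and a continuous Hermitian metric on $p^*\cL$. For $x\in\cX(\CC)$ and $0\ne\ell\in\cL_x$, these define a function
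$$\Psi_x:\cM_x\to\RR,\qquad \Psi_x(m)=-\log\|\ell\|_m$$
on the fiber of $p$, which is independent of $\ell$ up to a constant. For every $x$ we require:
\begin{enumerate}[(KN1)]
\item The topology of $\cM_x$ comes from a metric which is invariant under the stabilizer $G_x$ and has compact closed balls. Any two points are joined by a minimizing geodesic along which $\Psi_x$ is convex.
\item The minimizers of $\Psi_x$ form at most one $G_x$-orbit.
\item If $\Psi_x$ has a minimizer, then $G_x$ is reductive.
\end{enumerate}
The point $x$ is \emph{polystable} if $\Psi_x$ has a minimizer, and \emph{semistable} if its closure contains a polystable point. We write $\cX^{\sst}$ for the semistable locus and $K\subseteq|\cM|$ for the space of all minimizers.
\end{defns}

Each axiom concerns a single fiber. Nothing is assumed to be differentiable, $\cL$ need not be positive, and the metric on $\cM_x$ need not vary continuously with $x$.

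\begin{props}[Theorem \ref{kn_thm}]
For any Kempf--Ness functional:
\begin{enumerate}
\item $\cX^{\sst}$ is open in the classical topology, and the closure of each semistable point contains exactly one polystable point.
\item The resulting map $|\cX^{\sst}|\to K$ is locally an affine GIT quotient map.
\item If $\cX^{\sst}$ is Zariski open, it has a separated good moduli space $Y$, and $Y(\CC)$ is homeomorphic to $K$.
\item If $K$ is compact, then $\cX^{\sst}$ is Zariski open and $Y$ is proper.
\item If $|\cM|$ is compact, then so is $K$, and $x$ is polystable if and only if a non-zero vector over $x$ is a closed point of the total space of $\cL^{-1}$.
\end{enumerate}
\end{props}

Call a topological stack \emph{taut} if every section of a sheaf of sets over a closed substack extends to an open neighborhood. For instance, metrizable spaces are taut.

\begin{exthm}[Theorem \ref{existence}]
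The following are equivalent:
\begin{enumerate}[(i)]
\item $\cX$ admits a separated good moduli space.
\item $\cX$ is taut and its closed points have reductive stabilizers.
\item $(\cX,\oh_{\cX})$ carries a Kempf--Ness functional with $\cX^{\sst}=\cX$.
\end{enumerate}
\end{exthm}

\subsection{Outline of results}

Sections \ref{taut_sect} and \ref{constr_sect} treat the topological criterion, and Section \ref{zar_sect} gives a condition under which an open set is Zariski open. The Kempf--Ness theorem is proved in Section \ref{kn_sect} and its converse in Section \ref{converse_sect}. It follows that the existence of a separated good moduli space depends only on the underlying topological stack (Corollary \ref{invariance}). In Section \ref{git_sect} we return to group actions. There we extend Greb's theorem \cite{Gre}, that compact analytic Hilbert quotients of normal varieties are good quotients, to arbitrary open subsets of algebraic spaces.

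Our algebraic input is the slice theorem of Alper, Hall and Rydh \cite{AHR}; we do not use the criterion of \cite{AHLH}. We glue local quotients as in \cite{KM} and \cite{AFS}. Slices were first glued with the help of canonical metrics in specific moduli problems: for K\"ahler--Einstein Fano varieties by Odaka \cite{Oda} and Li--Wang--Xu \cite{LWX}, and for K\"ahler metrics of constant scalar curvature by Dervan--Naumann \cite{DN}. In the latter setting, Lemma \ref{strict}, Lemma \ref{trap} and the uniqueness in property (1) correspond to theorems of Chen \cite{Che}, Sz\'ekelyhidi \cite{Sze} and Chen--Sun \cite{CS}. Dervan \cite{Der} relates stability conditions on stacks to moment maps.

For a single object $x$, our axioms are close to those of Darvas and Rubinstein \cite{DR}. The use of geodesics which minimize the distance between orbits comes from that circle of ideas (see also \cite{BJ}). What is added here is the comparison between different objects.

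\subsection{Summary}

The main contribution is the equivalence of the algebraic, topological and variational conditions in the Existence Theorem. The key step is Lemma \ref{strict}, which uses convexity and an induction on stabilizer dimension in place of any gradient flow or implicit function theorem.

The results are confined to the complex numbers and do not address projectivity. The axioms are modeled on the epigraph of the Mabuchi functional, but we do not verify them in that example or in any other infinite-dimensional one.

\section{Notation}

All Artin stacks are of finite type over $\CC$ with affine diagonal, and points are $\CC$-points. Reductive groups may be disconnected. Topological terms refer to the classical topology unless we say ``Zariski''.

\subsection{The classical topology}

Let $U\to\cX$ be a smooth presentation with $U$ affine, and let $R=U\times_{\cX}U$. The groupoid $R(\CC)\rightrightarrows U(\CC)$ defines a topological stack (see \cite{Noo}), again denoted by $\cX$. For a topological stack $\cT$, we write $|\cT|$ for the space of isomorphism classes of points. Its open and closed subsets correspond to open and closed substacks. An open subset containing $x$ contains every point having $x$ in its closure.

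A constructible subset of $|\cX|$ has the same closure in the classical and Zariski topologies. In particular, an open constructible set is Zariski open. If $x'\neq x$ lies in the closure of $x$, then $\dim G_{x'}>\dim G_x$, so the closure of every point contains a closed point. The substack supported at $x$ is $BG_x$.

A representable morphism $p:\cT\to\cX$ amounts to a space $\cT_U$ over $U(\CC)$ with a continuous action of $R(\CC)$. It is \emph{open} (resp. \emph{\'etale}) if $\cT_U\to U(\CC)$ is open (resp. a local homeomorphism). The subspace $p^{-1}(x)\subseteq|\cT|$ is homeomorphic to $\cT_x/G_x$. If $p$ is open, its closure is $p^{-1}(\overline{\{x\}})$.

A \emph{sheaf} on a topological stack is a representable \'etale morphism to it. A section of a sheaf is an open embedding, and two sections agree on an open substack. We will use that a section of a sheaf over a closed subset of a metrizable space extends to a neighborhood (\cite[II.3.3.1]{God}).

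\subsection{Affine quotients}\label{affine}

Let $G$ be reductive with maximal compact subgroup $H$, so that $G=H\exp(i\fh)$. The space $H\backslash G$ has a complete Riemannian metric, invariant under right translations, whose geodesics are the curves $t\mapsto H\exp(it\eta)g$ with $\eta\in\fh$. All of them are minimizing. Let $V$ be a representation of $G$ with an $H$-invariant Hermitian norm, and let $\pi:V\to V\git G$ be the quotient. A vector is \emph{minimal} if it has the least norm in its orbit.

\begin{thm}[\cite{KN}, \cite{Nee}, \cite{Sch}]\label{classical}\quad
\begin{enumerate}[(i)]
\item For $v\in V$ and $\eta\in\fh$, the function $t\mapsto\|\exp(it\eta)v\|^2$ is convex.
\item An orbit contains a minimal vector if and only if it is closed. In that case its minimal vectors form one $H$-orbit and its stabilizers are reductive.
\item The restriction of $\pi$ to the set of minimal vectors is proper.
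\end{enumerate}
\end{thm}

By (ii) and (iii), $\pi$ takes closed $G$-stable sets to closed sets. Thus if $\cW=[A/G]$ with $A$ affine, and $q:\cW\to Z=A\git G$ is its good moduli space, then $|\cW|\to Z(\CC)$ is closed. Put $\cW_D=q^{-1}(D)$ for $D\subseteq Z(\CC)$. The unique closed point over $z\in Z(\CC)$ lies in the closure of every point over $z$. Hence the substacks $\cW_D$, with $D\ni z$ open, form a basis of its neighborhoods.

\subsection{Charts}

A \emph{chart at $x$} is an affine \'etale morphism $f:\cW=[A/G_x]\to\cX$, with $A$ affine, together with a fixed point $w\in A$ which maps to $x$ and at which $f$ induces an isomorphism of stabilizers. We always write $q:\cW\to Z$ for the good moduli space of a chart.

\begin{thm}[{\cite[Thm.~1.1, Thm.~4.12, Prop.~4.13]{AHR}}]\label{slice}\quad
\begin{enumerate}[(i)]
\item There is a chart at every point with reductive stabilizer.
\item If $\cX\to Y$ is a good moduli space, then every closed point has a chart such that $Z\to Y$ is \'etale and $\cW=\cX\times_YZ$.
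\item Let $\cX'\to\cX$ be an affine \'etale morphism of stacks with good moduli spaces $Y'$ and $Y$. Suppose that it sends closed points to closed points and induces isomorphisms of their stabilizers. Then $Y'\to Y$ is \'etale and $\cX'=\cX\times_YY'$.
\end{enumerate}
\end{thm}

\subsection{Orbistacks}\label{orbistacks}

A topological stack $\cM$ is an \emph{orbistack} if $|\cM|$ is Hausdorff and second countable, and $\cM$ is covered by open substacks $[S/H]$, where $H$ is a compact Lie group and $S$ is locally compact, Hausdorff and second countable. Then $|\cM|$ is locally compact and metrizable.

\begin{lem}\label{orbi_section}
Let $\cF$ be a sheaf on an orbistack and let $k$ be a point. Every element of $\cF_k$ fixed by the stabilizer of $k$ extends to a section near $k$.
\end{lem}

\begin{proof}
In a neighborhood $[S/H]$, the element defines an equivariant section over a compact orbit. Extend it to a section $\sigma$ over an $H$-stable neighborhood $S'$. The condition $\sigma(hs)=h\sigma(s)$ is open in $(h,s)\in H\times S'$. Since $H$ is compact, $\sigma$ is equivariant on a smaller $H$-stable neighborhood.
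\end{proof}

\section{Taut stacks}\label{taut_sect}

\begin{defn}
A topological stack $\cT$ is \emph{taut} if for every sheaf $\cF$ on $\cT$ and every closed substack $\cC$, each section of $\cF$ over $\cC$ extends to an open substack containing $\cC$.
\end{defn}

\begin{remark}\label{normal}
If $\cT$ is taut, disjoint closed subsets of $|\cT|$ have disjoint neighborhoods. Indeed, one applies the definition to their union and the constant sheaf with two elements.
\end{remark}

\begin{defn}
Let $Y$ be a metrizable space. A continuous map $\kappa:|\cT|\to Y$ is a \emph{topological Hilbert quotient} if every $y\in Y$ has an open neighborhood over which $\cT\to Y$ is isomorphic to $[S/G]\to\pi(S)$, with $y$ corresponding to $\pi(0)$. Here $G$, $V$ and $\pi$ are as in Section \ref{affine}, and $S\ni0$ is a closed $G$-stable subset of $\pi^{-1}(D)$ for some open $D\subseteq V\git G$.
\end{defn}

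\begin{prop}\label{hilbert_taut}
If $\cT$ has a topological Hilbert quotient $\kappa:|\cT|\to Y$, then $\cT$ is taut.
\end{prop}

\begin{proof}
The map $\kappa$ is closed. For $y\in Y$, let $x_y$ be the point corresponding to $0\in S$. It lies in the closure of every point of $\kappa^{-1}(y)$, and the preimages of neighborhoods of $y$ form a basis of its neighborhoods. Let $\cF$ be a sheaf on $\cT$. We claim that
\begin{equation}\label{stalk}
(\kappa_*\cF)_y\longrightarrow(\cF_{x_y})^{G}
\end{equation}
is bijective. It is injective because two sections agree on an open substack.

For surjectivity we use orbit convexity, as in \cite{Hei}. Regard $\cF$ as an equivariant sheaf on $S$. Since $H$ is compact, an element of $(\cF_0)^G$ extends to an $H$-equivariant section $\sigma$ over the intersection $B$ of $S$ with a small open ball around $0$. Suppose that $v$ and $gv$ lie in $B$, and write $g=h\exp(i\eta)$. By Theorem \ref{classical}(i), $v_t=\exp(it\eta)v$ lies in $B$ for $0\le t\le1$. The path $\exp(-it\eta)\sigma(v_t)$ in the discrete set $\cF_v$ is constant, so $\sigma(gv)=g\sigma(v)$. Therefore $\sigma$ extends to a $G$-equivariant section over the open set $G\cdot B$. This proves the claim.

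Now let $\cC$ be a closed substack. Then $\kappa(\cC)$ is closed, and $|\cC|\to\kappa(\cC)$ is again a topological Hilbert quotient. Applying \eqref{stalk} to both $\cT$ and $\cC$ shows that $(\kappa_*\cF)|_{\kappa(\cC)}\to\kappa_*(\cF|_{\cC})$ is an isomorphism. Thus a section of $\cF$ over $\cC$ is a section of $\kappa_*\cF$ over a closed subset of the metrizable space $Y$, and it extends to a neighborhood.
\end{proof}

\section{Construction of good moduli spaces}\label{constr_sect}

In this section $\cX$ is a taut Artin stack. Given a chart $f:\cW\to\cX$, call a closed point $c$ of $\cW$ \emph{regular} if $f(c)$ is closed and $G_c\to G_{f(c)}$ is an isomorphism.

\begin{lem}\label{embedding}
If $c$ is regular, then for every sufficiently small open $D\ni q(c)$, the morphism $\cW_D\to\cX$ is an open embedding of topological stacks, and its image contains the closure of each of its points.
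\end{lem}

\begin{proof}
Let $x=f(c)$. The point $c$ gives a section of the sheaf $\cW\to\cX$ over the closed substack $BG_x$. By tautness it extends to a neighborhood of $x$. The image of the extension is open and contains $c$, so it contains some $\cW_{D_0}$ with $D_0\ni q(c)$ open. Hence $\cW_{D_0}\to\cX$ is an open embedding.

By Remark \ref{normal}, $x$ has an open neighborhood $\cV$ whose closure lies in $f(\cW_{D_0})$. Let $D\subseteq D_0$ be so small that $f(\cW_D)\subseteq\cV$. For $\xi\in\cW_D$, the closure of $f(\xi)$ lies in $f(\cW_{D_0})$. It is therefore the image of the closure of $\xi$, which lies in $\cW_D$.
\end{proof}

\begin{lem}\label{regular_open}
The set of $z\in Z(\CC)$ such that the closed point over $z$ is regular is Zariski open.
\end{lem}

\begin{proof}
The set is open by Lemma \ref{embedding}, so it suffices to show that it is constructible. For a presentation $R\rightrightarrows U$ of an Artin stack, the image of $R$ in $U\times U$ is constructible. By \cite[IV.9.5.4]{EGA}, the set of $u\in U$ over which this image has closed fiber is constructible. Thus the closed points of $\cW$, and those of $\cX$, form constructible sets. The points where $f$ is not an isomorphism on stabilizers form the image of $f^*I_{\cX}\smallsetminus I_{\cW}$, where $I$ denotes the inertia stack. We conclude by Chevalley's theorem.
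\end{proof}

\begin{thm}\label{taut_good}
Suppose that $\cX$ is taut and that its closed points have reductive stabilizers. Then $\cX$ has a separated good moduli space $Y$, and $Y(\CC)$ has the quotient topology from $|\cX|$.
\end{thm}

\begin{proof}
By Theorem \ref{slice}(i) and Lemma \ref{regular_open}, every closed point has a chart all of whose closed points are regular. Finitely many of these cover $\cX$. Let $f:\cW\to\cX$ be their disjoint union, with good moduli space $Z$. The stack $\cR=\cW\times_{\cX}\cW$ is affine over $\cW$, so it has an affine good moduli space $Q$ of finite type (\cite[4.14, 4.16]{Alp}). The projections induce $q_1,q_2:Q\to Z$.

We describe $\cR$ over a neighborhood of a point $(z_1,z_2)\in Z\times Z$. Let $x_i\in\cX$ be the image of the closed point over $z_i$. Choose $D_i\ni z_i$ as in Lemma \ref{embedding}, and put $\cV_i=f(\cW_{D_i})$. The part of $\cR$ over $D_1\times D_2$ is
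$$\cW_{D_1}\times_{\cX}\cW_{D_2}\cong\cV_1\cap\cV_2.$$
If $x_1\ne x_2$, this is empty for small $D_i$, by Remark \ref{normal}. If $x_1=x_2$, then $\cV_1\cap\cV_2$ is an open neighborhood of $x_1$ which contains the closure of each of its points. Its preimage in $\cW_{D_i}$ is therefore a union of fibers of $q$, and after shrinking $D_1$ and $D_2$ we have $\cV_1=\cV_2$. To summarize:
\begin{enumerate}
\item[$(*)$] Every point of $Z\times Z$ has an open neighborhood $D_1\times D_2$ over which $\cR$ either is empty or projects isomorphically onto both $\cW_{D_1}$ and $\cW_{D_2}$.
\end{enumerate}

By $(*)$, both projections $\cR\to\cW$ send closed points to closed points and preserve their stabilizers. By Theorem \ref{slice}(iii), each $q_i$ is \'etale and $\cR=\cW\times_{Z,q_i}Q$. It follows that $\cR\times_{\cW}\cR$ has good moduli space $Q\times_ZQ$, so $Q\rightrightarrows Z$ is an \'etale groupoid.

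Using $(*)$ again, the part of $Q(\CC)$ over $D_1\times D_2$ is empty or maps bijectively, hence homeomorphically, onto $D_1$. In the second case it is the graph of a continuous map $D_1\to D_2$. Thus $Q(\CC)\to Z(\CC)\times Z(\CC)$ is a closed embedding of topological spaces, and $Q\to Z\times Z$ is proper by \cite[XII.3.2]{SGA1}. Being also unramified and injective, it is a closed immersion. So $Y=Z/Q$ is a separated algebraic space.

The morphism $\cW\to Z\to Y$ descends to $\phi:\cX\to Y$. The morphism $\cW\to\cX\times_YZ$ is an isomorphism, since its base change along the cover $\cW\to\cX$ is $\cR\to\cW\times_ZQ$. By descent (\cite[4.7]{Alp}), $\phi$ is a good moduli space. Locally on $Y(\CC)$ it is isomorphic to $q$, so $|\cX|\to Y(\CC)$ is closed and surjective.
\end{proof}

\section{Zariski openness}\label{zar_sect}

\begin{prop}\label{zariski}
Let $\Omega\subseteq|\cX|$ be open and quasi-compact. Suppose that the closure of each point of $\Omega$ contains a point of $\Omega$ with reductive stabilizer. Then $\Omega$ is Zariski open.
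\end{prop}

\begin{proof}
Choose a chart at each point of $\Omega$ with reductive stabilizer. The preimage of $\Omega$ in the chart contains $\cW_C$ for some compact neighborhood $C$ of $q(w)$. The images of the interiors of these sets cover $\Omega$, and finitely many of them suffice. Taking their disjoint union, we obtain an affine \'etale morphism $f:\cW\to\cX$, a morphism $q:\cW\to Z$ to an affine scheme, and a compact set $C\subseteq Z(\CC)$ with $\Omega=f(\cW_C)$.

Let $\cX'\subseteq\cX$ be an integral Zariski closed substack meeting $\Omega$. We claim that $\Omega$ contains a dense Zariski open substack of $\cX'$. By \cite[Tag 06RC]{Sta}, some dense Zariski open $\cX^\circ\subseteq\cX'$ is a gerbe over an irreducible variety $S$. Then $|\cX^\circ|=S(\CC)$ as topological spaces.

Let $\Gamma\subseteq S\times Z$ be the image of $\cW\times_{\cX}\cX^\circ$. It is constructible with finite fibers over $S$, so $\dim(\overline\Gamma\smallsetminus\Gamma)<\dim S$. After shrinking $S$, we may assume that $\Gamma$ is closed. Now $\Omega\cap|\cX^\circ|$ is the projection of $\Gamma\cap(S\times C)$, so it is closed in $S(\CC)$. It is also open, and it is non-empty because $|\cX^\circ|$ is dense in $|\cX'|$. Since $S(\CC)$ is connected, $|\cX^\circ|\subseteq\Omega$.

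The complement of $\Omega$ is Zariski dense in each irreducible component of its Zariski closure. By the claim, no such component meets $\Omega$. So the complement is Zariski closed.
\end{proof}

\section{Kempf--Ness functionals}\label{kn_sect}

Fix a Kempf--Ness functional $p:\cM\to\cX$ on $(\cX,\cL)$, as defined in Section \ref{intro_def}. By (KN1), the sublevel sets of $\Psi_x$ and its set of minimizers are path connected.

If $G_x$ acts on $\cL_x$ through the character $\chi$, then $\Psi_x(gm)=\Psi_x(m)+\log|\chi(g)|$. In particular, if $x$ is polystable, then $|\chi|=1$, so $\chi$ has finite order.

\begin{lem}\label{pullback}
If $f:\cW\to\cX$ is affine and \'etale, then $\cM_{\cW}=\cM\times_{\cX}\cW$, with the induced metric, is a Kempf--Ness functional on $(\cW,f^*\cL)$.
\end{lem}

\begin{proof}
Over an open substack $[S/H]$ of $\cM$ we have $\cM_{\cW}=[S'/H]$. Locally on $S$, the map $S'\to S$ is pulled back from an affine \'etale morphism of schemes. So $S'$ is locally compact, Hausdorff and second countable. Two points of $|\cM_{\cW}|$ either have different images in $|\cM|$ or lie in a common $S'/H$. Hence $\cM_{\cW}$ is an orbistack.

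The fiber over $\xi\in\cW$ is $\cM_{f(\xi)}$ with the same function, and $G_\xi$ has finite index in $G_{f(\xi)}$. This gives (KN1) and (KN3). The set of minimizers is connected and is a finite union of $G_\xi$-orbits. These orbits are closed since $|\cM_{\cW}|$ is Hausdorff, so there is at most one.
\end{proof}

\subsection{The affine case}

In the next two lemmas we take $\cX=\cW=[A/G]$, with $A$ affine and $G$ reductive, and we assume that some power of $\cL$ is trivial. A trivialization gives a continuous function $\Psi:|\cM|\to\RR$ which induces $\Psi_\xi$ on every fiber.

Let $\xi_0$ be a closed point which is polystable. By (KN2), there is a unique minimizer $k\in|\cM|$ over it. Put $c=\Psi(k)$ and $z=q(\xi_0)$.

\begin{lem}\label{strict}
If $\xi\ne\xi_0$ lies over $z$, then $\Psi>c$ on $\cM_\xi$, and $\inf_{\cM_\xi}\Psi=c$.
\end{lem}

\begin{proof}
Let $C=p^{-1}(\overline{\{\xi\}})$, which is the closure of $p^{-1}(\xi)$. Since $k\in C$, there are $m_n\in\cM_\xi$ converging to $k$ in $|\cM|$. Then $\Psi(m_n)\to c$, so it suffices to prove the first assertion. Every point of $\overline{\{\xi\}}$ lies over $z$. By descending induction on $\dim G_\xi$, we may therefore assume:
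\begin{equation}\label{induction}
\text{$k$ is the only point of $C\smallsetminus p^{-1}(\xi)$ at which $\Psi\le c$.}
\end{equation}

Suppose that $m\in\cM_\xi$ satisfies $\Psi(m)\le c$. Let $\delta$ be the distance to the orbit $G_\xi m$. It is a continuous function on $p^{-1}(\xi)=\cM_\xi/G_\xi$. Its sublevel sets are compact because closed balls are compact. Since $k\notin p^{-1}(\xi)$, the numbers $l_n=\delta(m_n)$ tend to infinity.

The orbit $G_\xi m$ is closed, so after translating $m_n$ by $G_\xi$ we may assume that $m_n$ has distance $l_n$ from $m$. Let $\gamma_n:[0,l_n]\to\cM_\xi$ be a unit speed geodesic from $m$ to $m_n$ as in (KN1). The triangle inequality and convexity give
\begin{equation}\label{convex}
\delta(\gamma_n(t))=t,\qquad
\Psi(\gamma_n(t))\le\Big(1-\frac t{l_n}\Big)\Psi(m)+\frac t{l_n}\Psi(m_n)\le\max\big(c,\Psi(m_n)\big).
\end{equation}

We claim that $\gamma_n(\sqrt{l_n})\to k$ in $|\cM|$. If not, there is a compact neighborhood $B$ of $k$ such that, for infinitely many $n$, the point $\gamma_n(\sqrt{l_n})$ lies outside $B$ while $m_n$ lies inside. For these $n$ we have $\gamma_n(t_n)\in\partial B$ for some $t_n\ge\sqrt{l_n}$. Let $k'\in\partial B\cap C$ be a limit point of this sequence. By \eqref{convex}, $\Psi(k')\le c$. Moreover $k'\notin p^{-1}(\xi)$, since $\delta(\gamma_n(t_n))\to\infty$. By \eqref{induction}, $k'=k$. This is impossible because $k\notin\partial B$, and the claim follows.

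The claim and \eqref{convex} give $c=\lim\Psi(\gamma_n(\sqrt{l_n}))\le\Psi(m)$. This holds for every $m$ with $\Psi(m)\le c$. Hence $\Psi\ge c$ on $\cM_\xi$, and $m$ is a minimizer. Finally, the points $\gamma_n(1)$ have a limit point $m'\in\cM_\xi$. By \eqref{convex}, $\Psi(m')\le c$ and $\delta(m')=1$. Thus $m$ and $m'$ are minimizers in different orbits, contradicting (KN2).
\end{proof}

\begin{lem}\label{trap}
Let $B\subseteq|\cM|$ be a compact neighborhood of $k$. There are $a>c$ and an open set $D\ni z$ such that for every $\xi\in\cW_D$:
\begin{enumerate}[(i)]
\item The set $\{\Psi<a\}\subseteq\cM_\xi$ is non-empty and maps into $B$.
\item $\Psi_\xi$ is bounded below, and $\xi$ is polystable if and only if it is closed.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{strict} and (KN2), $\Psi>c$ on the compact set $\partial B\cap(qp)^{-1}(z)$. Choose $a>c$ such that $\Psi>a$ on this set. The image of $\partial B\cap\{\Psi\le a\}$ in $Z(\CC)$ is compact and does not contain $z$. Choose $D$ disjoint from it. The set $p(B^\circ\cap\{\Psi<a\})$ is an open neighborhood of $\xi_0$, so we may also assume that it contains $\cW_D$.

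For $\xi\in\cW_D$, the image in $|\cM|$ of $\{\Psi<a\}\subseteq\cM_\xi$ is connected, meets the interior $B^\circ$, and misses $\partial B$. This proves (i) and shows that $\Psi_\xi$ is bounded below.

If $\xi$ is closed, then $p^{-1}(\xi)\cap B$ is compact, so the infimum is attained. If $\xi$ is not closed, the closed point over $q(\xi)$ is polystable by what was just shown. Lemma \ref{strict}, applied to that point, shows that $\Psi_\xi$ does not attain its infimum.
\end{proof}

\subsection{The general case}

Let $\widehat\cX$ denote the total space of $\cL^{-1}$.

\begin{thm}\label{kn_thm}
For any Kempf--Ness functional on $(\cX,\cL)$:
\begin{enumerate}[(i)]
\item $\cX^{\sst}$ is open. If $x$ is semistable, then $\Psi_x$ is bounded below and the closure of $x$ contains exactly one polystable point.
\item The map $\kappa:|\cX^{\sst}|\to K$, which sends $x$ to the minimizer over that point, is a topological Hilbert quotient. The closed points of $\cX^{\sst}$ are the polystable points.
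\item If $\cX^{\sst}$ is Zariski open, it has a separated good moduli space $Y$, and $\kappa$ induces a homeomorphism $Y(\CC)\cong K$.
\item If $K$ is compact, then $\cX^{\sst}$ is Zariski open and $Y$ is proper.
\item Suppose that $|\cM|$ is compact. Then $K$ is compact. If $\hat x\in\widehat\cX$ is a non-zero vector over $x$, then
\begin{align*}
x\text{ is semistable}&\iff\Psi_x\text{ is bounded below}\\
&\iff\text{the closure of $\hat x$ misses the zero section,}\\
x\text{ is polystable}&\iff\hat x\text{ is closed in }\widehat\cX.
\end{align*}
\end{enumerate}
\end{thm}

\noindent\emph{Proof of (i)}: Let $x$ be polystable, with minimizer $k\in K$. By (KN3), there is a chart $f:(\cW,w)\to(\cX,x)$. The group $G_x$ acts trivially on some power of $\cL_x$. By reductivity, that power of $f^*\cL$ has a section which is non-zero at $w$. After shrinking $Z$, this section is a trivialization. By Lemma \ref{pullback}, the results of the affine case apply to $\cM_{\cW}\to\cW$ with $\xi_0=w$.

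The point $w$ is a $G_x$-fixed element of the fiber $\cW_x$. By Lemma \ref{orbi_section}, it extends to a section of $\cM_{\cW}\to\cM$ near $k$. So the minimizer over $w$ has an open neighborhood $\cM'\subseteq\cM_{\cW}$ such that $\cM'\to\cM$ is an open embedding. Choose a compact neighborhood $B\subseteq|\cM'|$ of this minimizer, and let $a$ and $D$ be as in Lemma \ref{trap}.

We claim that $\cW_D\to\cX$ is an open embedding. Since it is \'etale, it suffices to show that any two elements $\xi_1,\xi_2$ of its fiber over a point $x'$ are equal. The fiber of $\cM_{\cW}\to\cX$ over $x'$ is $\cM_{x'}\times\cW_{x'}$. The functions $\Psi(\cdot,\xi_1)$ and $\Psi(\cdot,\xi_2)$ on $\cM_{x'}$ differ by a constant. Therefore the non-empty sets $\{\Psi(\cdot,\xi_i)<a\}$ are nested and have a common point $m$. Both $(m,\xi_1)$ and $(m,\xi_2)$ lie in the fiber of $\cM'\to\cM$ over $m$, so $\xi_1=\xi_2$.

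By Lemma \ref{trap}(ii), every point of $f(\cW_D)$ is semistable and its function is bounded below. Conversely, $f(\cW_D)$ contains every point having $x$ in its closure. So $\cX^{\sst}$ is the union of these open substacks.

Given two distinct polystable points, choose their sets $B$ to have disjoint images in $|\cM|$. If a point $x'$ lay in both of the resulting open substacks, then $\Psi_{x'}$ would have two disjoint non-empty sublevel sets, which is absurd. Thus distinct polystable points have disjoint neighborhoods, and they cannot lie in the closure of one point.

\medskip
\noindent\emph{Proof of (ii)}: Keep the above notation, and identify $\cW_D$ with its image in $\cX$. The set $K_D=K\cap p^{-1}(\cW_D)$ is an open neighborhood of $k$ in $K$, and $\kappa^{-1}(K_D)=|\cW_D|$. By Lemma \ref{trap}(ii), the continuous map $qp:K_D\to D$ is bijective and identifies $\kappa$ with $q$. Its inverse is continuous by Lemma \ref{trap}(i), applied at each closed point of $\cW_D$. An equivariant closed embedding of $A$ in a representation, sending $w$ to $0$, now exhibits $\kappa$ as a topological Hilbert quotient near $k$. The description of the closed points follows from Lemma \ref{trap}(ii).

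\medskip
\noindent\emph{Proof of (iii)}: By (ii), (KN3) and Proposition \ref{hilbert_taut}, Theorem \ref{taut_good} applies to $\cX^{\sst}$. Both $Y(\CC)$ and $K$ are the quotient space of $|\cX^{\sst}|$ obtained by identifying points whose closures contain the same closed point.

\medskip
\noindent\emph{Proof of (iv)}: Any open set containing $p(K)$ contains $\cX^{\sst}$. Hence $|\cX^{\sst}|$ is quasi-compact, and it is Zariski open by Proposition \ref{zariski}. The space $Y$ is separated and $Y(\CC)$ is compact. So $Y$ is proper, by Chow's lemma and \cite[XII.3.2]{SGA1}.

\medskip
\noindent\emph{Proof of (v)}: Let $\hat p:\widehat\cM\to\widehat\cX$ be the base change of $p$, and let $N:|\widehat\cM|\to[0,\infty)$ be the norm. Since $|\cM|$ is compact, $N$ is proper. On the fiber over $\hat x$ it equals $e^{\Psi_x}$. Let $\nu(\hat x)$ be the infimum of $N$ on this fiber. Since $\hat p$ is open, $\nu$ is upper semi-continuous. Thus $K$ is compact, being the image of the compact set $\{N=1\}\cap\{\nu\circ\hat p\ge1\}$.

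The set $C=\hat p^{-1}(\overline{\{\hat x\}})$ is the closure of $\hat p^{-1}(\hat x)$. So $N$ attains a minimum on $C$, equal to $\nu(\hat x)$. This minimum is positive exactly when $\Psi_x$ is bounded below, and also exactly when $\overline{\{\hat x\}}$ misses the zero section. If it is positive, a point where it is attained minimizes $N$ on its own fiber, so $x$ is semistable. Together with (i), this proves the first two equivalences.

If $\hat x$ is closed, the minimum is attained over $\hat x$, so $x$ is polystable. Conversely, let $x$ be polystable, and let $\hat x'$ be a closed point in the closure of $\hat x$. It is non-zero, so its image $x'$ is polystable. By (i), $x'=x$. Then $\hat x$ is a non-zero multiple of $\hat x'$, and it is therefore closed. \qed

\begin{cor}[Hilbert--Mumford criterion]
Suppose that $|\cM|$ is compact and that the closed points of $\cX$ have reductive stabilizers. Then $x$ fails to be semistable if and only if there is a morphism $[\AA^1/\GG_m]\to\widehat\cX$ sending $1$ to $\hat x$ and $0$ into the zero section.
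\end{cor}

\begin{proof}
One direction is immediate from Theorem \ref{kn_thm}(v). If $x$ is not semistable, the closure of $\hat x$ contains a closed point of the zero section. Choose a chart at this point of $\cX$. The pullback of $\widehat\cX$ to the chart is $[A'/G]$, with $A'$ affine and $G$ reductive. Finitely many orbits lie over $\hat x$, and the closure of one of them meets the zero section. By \cite[Thm.~1.4]{Kem}, a point of this orbit tends to the zero section under a one-parameter subgroup of $G$. This gives the required morphism.
\end{proof}

\section{Converse statements}\label{converse_sect}

A stack with a good moduli space is locally a quotient, but the group changes from chart to chart. There is thus no single space of metrics on which to add up the local Kempf--Ness functions. We use the product of the local spaces, and we let a factor disappear where its weight in a partition of unity vanishes.

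\begin{thm}\label{converse}
If $\phi:\cX\to Y$ is a good moduli space with $Y$ separated, then $(\cX,\oh_{\cX})$ carries a Kempf--Ness functional whose polystable points are the closed points of $\cX$.
\end{thm}

\begin{proof}
\emph{Local data.} The space $Y(\CC)$ is locally compact, Hausdorff and second countable. By Theorem \ref{slice}(ii), there are countably many charts $[A_i/G_i]=\cX\times_YZ_i$ and open sets $D_i\subseteq Z_i(\CC)$ which map homeomorphically onto the members of a locally finite open cover of $Y(\CC)$. We identify $D_i$ with its image. Choose a continuous partition of unity $\{\rho_i\}$ with $\operatorname{supp}\rho_i\subseteq D_i$, and put $I(y)=\{i:\rho_i(y)>0\}$.

Let $H_i\subseteq G_i$ be a maximal compact subgroup, and let $A_i^\circ\subseteq A_i(\CC)$ be the preimage of $D_i$. Then $\cP_i=[A_i^\circ/H_i]\to\phi^{-1}(D_i)$ is a fiber bundle with fiber $H_i\backslash G_i$. Its fibers carry the invariant metrics of Section \ref{affine}.

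Put $A_{ii}=A_i$, and $A_{ij}=A_i\times_{\cX}A_j$ for $i<j$. These schemes are affine, since $\cX$ has affine diagonal. Choose a closed equivariant embedding of $A_{ij}$ in a representation of $G_i\times G_j$, or of $G_i$ if $i=j$. Let $\psi_{ij}$ be the square of a Hermitian norm on this representation which is invariant under $H_i$ and $H_j$.

For a finite non-empty set $I$ of indices, let $A_I$ be the fiber product of the $A_i$, $i\in I$, over $\cX$, and let $G_I=\prod_{i\in I}G_i$. The morphism
\begin{equation}\label{closed_emb}
A_I\longrightarrow\prod_{i\le j\text{ in }I}A_{ij}
\end{equation}
is a closed immersion, because $A_I$ is the fiber product of the $A_{i_0j}$ over $A_{i_0}$, where $i_0=\min I$. For $y\in\bigcap_{i\in I}D_i$, let $A_{I,y}\subseteq A_I$ be the Zariski closed set where each component lies over $y\in D_i$. Then $[A_{I,y}/G_I]=\phi^{-1}(y)$.

\medskip
\noindent\emph{The fibers.} For $x\in\cX$ with $y=\phi(x)$, define
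$$P_x=\prod_{i\in I(y)}(\cP_i)_x,\qquad
E_x(m)=\sum_{i\le j\text{ in }I(y)}\rho_i(y)\rho_j(y)\,\psi_{ij}(m_i,m_j),$$
$$\cM_x=\{(m,t)\in P_x\times\RR:\ t\ge E_x(m)\},\qquad\Psi_x(m,t)=t.$$
Let $I=I(y)$, and let $v\in A_{I,y}$ lie over $x$. Then $P_x=H_I\backslash G_I$, where $H_I=\prod_{i\in I}H_i$. By \eqref{closed_emb}, $E_x$ is the function $g\mapsto\|gv\|^2$ for a closed equivariant embedding of $A_I$ in a representation with an $H_I$-invariant norm.

By Theorem \ref{classical}(i), $\cM_x$ is a closed convex subset of $P_x\times\RR$. The function $t$ is affine along geodesics, so (KN1) holds. The minimizers of $\Psi_x$ correspond to those of $E_x$. By Theorem \ref{classical}(ii), they exist exactly when $x$ is closed, and (KN2) and (KN3) hold.

\medskip
\noindent\emph{The topology.} For a space $T$ mapping to $\cX$, let $\cM_T$ be the set of triples $(u,m,t)$ with $u\in T$ and $(m,t)\in\cM_u$. Give it the coarsest topology in which $u$ and $t$ are continuous and each $m_i$ is continuous on the open set $\{\rho_i>0\}$. This is compatible with base change, so it defines a representable surjection $p:\cM\to\cX$. We give $p^*\oh_{\cX}$ the metric $\|1\|=e^{-t}$.

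To see that $p$ is open, let $(u,m,t)\in\cM_U$, and let $y$ be the image of $u$ in $Y$. For each of the finitely many $i$ with $y\in\operatorname{supp}\rho_i$, choose a section $s_i$ of $\cP_i$ near $u$, passing through $m_i$ if $i\in I(y)$. All other $\rho_i$ vanish near $y$, so $E_{u'}(s(u'))$ is continuous in $u'$. Thus
$$u'\longmapsto\big(u',\ s(u'),\ \max\{t,E_{u'}(s(u'))\}\big)$$
is a continuous local section of $\cM_U\to U(\CC)$ through $(u,m,t)$. Hence $p$ is open.

It remains to show that $\cM$ is an orbistack. Over $O_i=\{\rho_i>0\}$ we have $\cM=[S_i/H_i]$, where $S_i=\cM\times_{\cP_i}A_i^\circ$. A point of $S_i$ consists of a point of $A_i^\circ$ over some $y\in O_i$, the components $m_j$ for $j\in I(y)\smallsetminus\{i\}$, and the number $t$. This description shows that $S_i$ is Hausdorff and second countable. Since $Y(\CC)$ is Hausdorff, $|\cM|$ is Hausdorff and second countable as well.

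For local compactness, we show that $(y,t):S_i\to O_i\times\RR$ is proper. Take a sequence in $S_i$ with $(y_n,t_n)\to(y,t)\in O_i\times\RR$, and put $I=I(y)$. For large $n$ we have $I\subseteq I(y_n)$. Lift the components indexed by $I$ to a point $v_n\in A_{I,y_n}$, keeping the given point of $A_i^\circ$. For $j\le l$ in $I$, the numbers
$$\psi_{jl}(v_n)\le\frac{t_n}{\rho_j(y_n)\rho_l(y_n)}$$
are bounded. By \eqref{closed_emb}, a subsequence of $(v_n)$ converges to some $v\in A_{I,y}$. All terms of $E$ are non-negative, so $E(v)\le t$, and $(v,t)$ defines a point of $S_i$. The components with index outside $I$ impose no condition on convergence to this point. So the subsequence converges to it in $S_i$.
\end{proof}

\begin{thm}\label{existence}
Let $\cX$ be an Artin stack of finite type over $\CC$ with affine diagonal. The following are equivalent:
\begin{enumerate}[(i)]
\item $\cX$ admits a separated good moduli space.
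\item $\cX$ is taut and its closed points have reductive stabilizers.
\item $(\cX,\oh_{\cX})$ carries a Kempf--Ness functional with $\cX^{\sst}=\cX$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{converse} gives (i)$\implies$(iii). Theorem \ref{kn_thm}(ii), (KN3) and Proposition \ref{hilbert_taut} give (iii)$\implies$(ii). Theorem \ref{taut_good} gives (ii)$\implies$(i).
\end{proof}

\begin{cor}\label{invariance}
Suppose that $\cX$ and $\cX'$ are isomorphic as topological stacks, for instance because their analytifications are isomorphic. If $\cX$ has a separated good moduli space, then so does $\cX'$.
\end{cor}

\begin{proof}
A linear algebraic group is reductive if and only if its real dimension is twice that of a maximal compact subgroup. So condition (ii) of Theorem \ref{existence} involves only the topological stack.
\end{proof}

\section{Examples}

\begin{example}
Tautness is stronger than the separation of closed points. Let $\GG_m$ act on $\AA^2\smallsetminus\{0\}$ with weights $0$ and $1$. The closed points of the quotient stack are separated by the first coordinate. However, the two punctured axes are disjoint closed sets without disjoint neighborhoods.

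Tautness is also stronger than the conclusion of Remark \ref{normal}. Let $C$ be the nodal cubic. The stack $[C/\GG_m]$ has one closed point, whose only neighborhood is the whole stack. The connected \'etale double cover of $C$ defines a sheaf with a section over this point and no global section.
\end{example}

\begin{example}
None of the three axioms can be omitted. In each case below, $\cL$ is trivial and every point is semistable, but there is no good moduli space.
\begin{enumerate}
\item Take $[\PP^1/S^1]\to[\PP^1/\GG_m]$ with $\Psi(u)=|u|^2/(1+|u|^2)$. Only (KN1) fails. The sublevel sets in each fiber are still connected, so their connectedness cannot replace convexity.
\item Take the same morphism with $\Psi=0$. Only (KN2) fails.
\item Take the morphism from a point to $B\GG_a$, with $\Psi=0$. Only (KN3) fails.
\end{enumerate}
\end{example}

\begin{example}
If $K$ is not compact, $\cX^{\sst}$ need not be Zariski open. Let $\cX=\AA^1$ and $\cM=\CC\times\RR$, with $\Psi(x,t)=e^t+a(x)e^{-t}$ for a continuous function $a\ge0$. Then $\cX^{\sst}=\{a>0\}$, which can be any open subset of $\CC$.
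\end{example}

\section{Geometric Invariant Theory}\label{git_sect}

We now specialize to a reductive group $G$, with maximal compact subgroup $H$, acting on a separated algebraic space $X$ of finite type over $\CC$. A \emph{good quotient} of $X$ is a good moduli space of $[X/G]$.

\subsection{Convex linearizations}

Let $L$ be a $G$-linearized line bundle on $X$ with a continuous $H$-invariant metric. Call the metric \emph{orbitwise convex} if, for all $x\in X$, $0\ne\ell\in L_x$ and $\eta\in\fh$, the function $t\mapsto-\log\|\exp(it\eta)\ell\|$ is convex, and is constant on no interval unless $\eta$ lies in the Lie algebra of $G_x$. The Fubini--Study metric on $\oh(1)$ is an example. In general, $L$ need not be ample and $X$ need not be a scheme.

\begin{cor}
Suppose that $X$ is proper and that $L$ has an orbitwise convex metric. Let $X^{\sst}$ be the set of $x$ such that the orbit closure of a non-zero vector in $L_x^{-1}$ misses the zero section. Then $X^{\sst}$ is Zariski open and has a proper good quotient.
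\end{cor}

\begin{proof}
Take $\cM=[X(\CC)/H]$, so that $\cM_x=H\backslash G$ and $\Psi_x(Hg)=-\log\|g\ell\|$. Then (KN1) holds. Suppose that $\Psi_x$ has a minimizer. After moving $x$ in its orbit, we may assume that it is the coset $H$.

If $H\exp(i\eta)$ is another minimizer, then $\Psi_x$ is constant on the geodesic between the two. So $\eta$ lies in the Lie algebra of $G_x$, and $\exp(i\eta)\in G_x$. This gives (KN2). If $g=h\exp(i\eta)\in G_x$, then $Hg$ is a minimizer, so $\eta$ lies in the Lie algebra of $H\cap G_x$ and $h\in H\cap G_x$. Thus the compact group $H\cap G_x$ is Zariski dense in $G_x$, which gives (KN3). Now apply Theorem \ref{kn_thm}(iv) and (v).
\end{proof}

\subsection{Analytic quotients}

Let $\Omega\subseteq X(\CC)$ be open and $G$-stable, with its reduced analytic structure. An \emph{analytic Hilbert quotient} of $\Omega$ is an invariant, locally Stein holomorphic surjection $\kappa:\Omega\to Q$ onto a Hausdorff complex space with $\oh_Q=(\kappa_*\oh_\Omega)^G$.

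\begin{cor}[Generalization of \cite{Gre}]
Suppose that $\Omega$ has an analytic Hilbert quotient $Q$. If $Q$ is compact, then $\Omega$ is Zariski open. If $\Omega$ is Zariski open, then it has a separated good quotient.
\end{cor}

\begin{proof}
We use the holomorphic slice theorem (\cite{Sno}, \cite{Hei}). It states that each fiber of $\kappa$ contains a unique closed orbit $Gx$, that $G_x$ is reductive, and that a saturated neighborhood of this orbit has the form $G\times^{G_x}S$. Here $S$ is a closed invariant analytic subset of a saturated neighborhood of $0$ in a representation of $G_x$, and $x$ corresponds to $0$.

Thus $|[\Omega/G]|\to Q$ is a topological Hilbert quotient. It is closed with quasi-compact fibers, so its source is quasi-compact when $Q$ is compact. The first assertion now follows from Proposition \ref{zariski}. The second follows from Proposition \ref{hilbert_taut} and Theorem \ref{taut_good}.
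\end{proof}

\end{document}
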